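\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definiz}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\BB}{\mathbf B}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sh}{\mathcal S}
\newcommand{\WW}{\mathcal W}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\net}{\operatorname{net}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Closed minimal submanifolds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
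Given a closed Riemannian manifold of dimension $n$, with any smooth metric, and an integer $3\le k\le n-1$, we construct smooth closed immersed minimal submanifolds of dimension $k$. We prove that
(a) there are infinitely many of them, and a sequence of them is equidistributed in the Grassmann bundle;
(b) every homology class which contains a closed immersed submanifold contains a connected minimal one.
\end{abstract}

\section{Introduction}

Closed minimal submanifolds of higher dimension and codimension are usually obtained from symmetries, or from first order equations such as those of the calibrated geometries of Harvey and Lawson \cite{hl}. Such equations are scarce. For instance, the Cayley condition extends to K\"ahler fourfolds as the equality of the two K\"ahler angles. But Ghigi \cite{gh} and Salavessa and Valli \cite{sv} showed that, if the metric is K\"ahler--Einstein with non-zero scalar curvature, its only minimal solutions are complex or Lagrangian. One is left with a basic question: does a closed Riemannian manifold $M^n$, without any special structure, contain a smooth closed minimal submanifold of a given dimension $k$?

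Almgren \cite{al} produced a stationary integral varifold for every $k$. For $k=n-1\le 6$, Pitts \cite{pi} and Schoen and Simon \cite{ss} obtained a smooth embedded hypersurface. In this range there are infinitely many, by Song \cite{so}, and for generic metrics they equidistribute, by Marques, Neves and Song \cite{mns}. Li and Wang \cite{lw} obtained smooth hypersurfaces for generic metrics when $n=8$. For $k=2$ there are existence theorems for branched immersions \cite{su,pr}. For $3\le k\le n-2$, and for $k=n-1\ge7$, variational methods yield objects which may be singular. As far as we know, the question was open in all these cases, even for immersions.

In this paper we answer it for immersions. We first construct a complete minimal submanifold of $\R^n$ which acts on its asymptotic planes like a spring. Then we take very many closed submanifolds of $M$, which are not minimal but whose mean curvatures cancel on average, and we tie them together with small copies of this model, placed at random. We invert the linearized equation of the resulting network, and finally we solve the minimal surface equation. This gives the following two results. In both, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n$, and $3\le k\le n-1$. We write $|N|$ for the varifold of $N$.

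\begin{teo}\label{I}
$M$ contains infinitely many smooth closed connected immersed minimal submanifolds $N_j$ of dimension $k$, with distinct images. They can be chosen so that $|N_j|/\vol(N_j)$ converges to the uniform measure on the bundle of $k$-planes of $M$, and so that each is a connected sum of copies of $S^1\times S^{k-1}$.
\end{teo}

\begin{teo}\label{II}
Let $\Sigma_0$ be a closed oriented immersed $k$-dimensional submanifold of $M$, possibly empty. Let $\mu$ be a stationary $k$-varifold of mass one, with smooth positive density on the bundle of $k$-planes. Then there are smooth closed connected oriented immersed minimal submanifolds $N_j$ such that
\[
[N_j]=[\Sigma_0]\in H_k(M,\mathbb Z),\qquad |N_j|/\vol(N_j)\rightharpoonup\mu .
\]
\end{teo}

If $M$ is oriented, it follows from Thom's theorem \cite{th} that $H_k(M,\mathbb Q)$ is spanned by smooth immersed minimal submanifolds. We also deduce that the dichotomy of \cite{gh,sv} has no counterpart for K\"ahler angles which are only close in measure (Corollary \ref{angles}). We do not claim that the $N_j$ are embedded or volume-minimizing. The proof uses the decay of the Green function of $\R^k$, and does not cover $k\le2$.

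Several ingredients have precedents. Planar ends were added to minimal hypersurfaces by Fakhi and Pacard \cite{fp}. The treatment of necks as point forces is familiar from the work of Traizet \cite{tz} and Kapouleas \cite{ka}. That many small holes produce a term of order zero goes back to homogenization theory \cite{cm}. Kahn and Markovic \cite{km} assembled closed surfaces from a large equidistributed stock of pieces.

\section{Minimal submanifolds of $\R^n$ with planar ends}

For an immersion $F$ and an ambient metric $G$, let $\HH_G(F)$ be minus the first variation of volume. This is the mean curvature, regarded as a density with values in the ambient covectors. It is a quasilinear operator in divergence form. It annihilates the tangent planes, so it vanishes as soon as it vanishes on a transversal bundle.

Let $\Gamma$ be the positive fundamental solution of $-\Delta$ on $\R^k$. An end of a minimal submanifold $X\subset\R^n$ is \emph{planar} if it is the graph, over the exterior of a ball in an affine plane $d+P$ with $d\in P^\perp$, of a function $h$ with $\nabla^jh=O(|y|^{2-k-j})$. Its \emph{force} $a$ is minus the integral of the outward conormal over a cross-section. Then $a\in P^\perp$ and $h=a\Gamma+O(|y|^{1-k})$. If $X$ is complete with finitely many ends, all planar, then
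\begin{equation}\label{balance}
\textstyle\sum_i a_i=0 .
\end{equation}
For any other constant metric the same holds, with $a_i$ a covector which annihilates $P_i$.

We write $\|f\|_A=(|A|^{-1}\int_A|f|^{2k})^{1/2k}$. Let $\rho$ be one plus the distance from a point of $X$, and let $\WW^j_\beta$ be the space with norm
\[
\sup_{x\in X}\ \sum_{i\le j}\rho(x)^{i-\beta}\|\nabla^i\xi\|_{B(x,\rho(x)/10)} .
\]
The norm of $\WW^2_\beta$ controls $\xi$ and $\nabla\xi$ pointwise. We use the standard theory of operators asymptotic to the Euclidean Laplacian (cf.\ \cite{lm}). For $2-k<\beta<0$ the Jacobi operator $J:\WW^2_\beta\to\WW^0_{\beta-2}$ is Fredholm of index zero. Its kernel consists of the decaying Jacobi fields, and its image is their annihilator.

\begin{lemma}\label{simplex}
For distinct $x_1,\dots,x_{k+1}\in\R^k$ with $\sum x_j=0$, for $\sigma_j>0$ and for $t\in\R^k$, put
\[
T_j=\sum_{i\ne j}\sigma_i^{k-1}\nabla\Gamma(x_j-x_i),\qquad
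\Psi(x,\sigma,t)=(T_j,\ h_0\sigma_j-T_j\cdot t)_{j=1}^{k+1},
\]
where $h_0>0$ is a constant. Then $d\Psi$ is invertible when $x$ is a regular simplex with unit edges, $\sigma_j=1$ and $t=0$.
\end{lemma}

\begin{proof}
Source and target have dimension $(k+1)^2$. Let $(\dot x,\dot\sigma,\dot t)$ be in the kernel. The identity $\sum\sigma_j^{k-1}T_j=0$ gives $\sum\dot\sigma_jT_j=0$. As $h_0\dot\sigma_j=T_j\cdot\dot t$, we get $\sum\dot\sigma_j^2=0$. The $T_j$ are non-zero multiples of the $x_j$, so $\dot t=0$. Thus $\dot x$ is in the kernel of the Hessian of $\sum_{i<j}\Gamma(x_i-x_j)$.

Write $\dot x_j=Ax_j$ and let $e$ run over the edges. Since $\sum e\otimes e=\frac{k+1}2\operatorname{Id}$, the Hessian is a positive multiple of
\[
k\sum_e\ip{e}{Ae}^2-\frac{k+1}2|A|^2 .
\]
Skew and symmetric matrices are orthogonal for this form, and it is negative on the former. The tensors $e\otimes e$ have Gram matrix $\operatorname{Id}+\frac14Z$, where $Z$ is the adjacency matrix of the line graph of the complete graph on $k+1$ vertices. The eigenvalues of $Z$ are $2(k-1)$, $k-3$ and $-2$. So on symmetric matrices the form has eigenvalues $(k^2-1)/2$, $(k+1)(k-2)/4$ and $-1/2$. None is zero.
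\end{proof}

\begin{prop}\label{junction}
There are $k+2$ oriented affine $k$-planes in $\R^n$ with the following property. For all nearby planes $d_i+P_i$, $0\le i\le k+1$, and all constant metrics near the Euclidean one, there is a complete oriented immersed minimal submanifold $X$ with planar ends asymptotic to these planes. It is a sphere with $k+2$ punctures, it depends smoothly on the data, and:
\begin{itemize}
\item[(a)] $J:\WW^2_\beta\to\WW^0_{\beta-2}$ is invertible for $2-k<\beta<0$;
\item[(b)] the $P_i$ are distinct, and any $k+1$ of them intersect in $\{0\}$;
\item[(c)] for the Euclidean metric, the endomorphism $B=-\partial a/\partial d$ of $\bigoplus P_i^\perp$ is symmetric and non-negative, and its kernel consists of the translations $(\pi_{P_i^\perp}t)_i$, $t\in\R^n$.
\end{itemize}
\end{prop}

\begin{proof}
We first work in $\R^{k+1}=\R^k\times\R$, with $\beta=-1/2$. Hypersurfaces are deformed along a transversal field which is vertical on the ends.

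\emph{The catenoid.} Let $C$ be the catenoid whose lower end is asymptotic to height $0$ and has force $(0,1)$. Its upper end is asymptotic to some height $h_0>0$. Its decaying Jacobi fields are the horizontal translations, which have order exactly $|y|^{1-k}$. To see this, expand in spherical harmonics. In degree $0$ the solutions come from the vertical translation and the dilation, and no combination decays at both ends. In degree $1$ the second solution is a rotation, which grows. In higher degree, divide by the positive radial part of a translation and apply the maximum principle.

By Green's formula, the translations pair non-degenerately with the images under $J$ of the linear functions $\tau\cdot y$, cut off to the upper end. Hence $J$ is onto if these \emph{tilts} are added to $\WW^2_\beta$.

\emph{Gluing.} Let $(x,\sigma)$ be near the point of Lemma \ref{simplex}, and let $L$ be large. Put $C_j=\sigma_jC+(Lx_j,0)$, with lower end the graph of $h_j$. Let $\eta_i$ vanish on $B(Lx_i,\sqrt L)$ and equal $1$ outside $B(Lx_i,2\sqrt L)$. Replace all the lower ends by the single graph of $\sum_jh_j\prod_{i\ne j}\eta_i$. Let $\rho$ now be one plus the distance to the nearest neck. The cut-offs produce mean curvature $O(L^{1-k})$ where $\rho\sim\sqrt L$. The nonlinear terms produce $O(\rho^{2-3k})$ where $\rho\gtrsim\sqrt L$. So the mean curvature has norm $O(L^{9/4-k})$ in $\WW^0_{\beta-2}$.

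Allow a tilt $\tau_j\cdot(y-Lx_j)$ on each upper end. Then the linearization has a right inverse bounded independently of $L$. Indeed, split the datum according to the nearest neck, solve on $C_j$, and multiply by $\prod_{i\ne j}\eta_i$ on the lower end. The cut-offs cause a relative error $O(L^{-1/4})$, and the change of coefficients a relative error $o(1)$. Right inverses with a given bound form a convex set, so by a partition of unity we may choose them smoothly in $(x,\sigma)$. The contraction principle gives a smooth family of minimal hypersurfaces $X(x,\sigma)$, with corrections of norm $O(L^{9/4-k})$. The minimal surface equation improves the decay of the ends to $|y|^{2-k}$.

\emph{The asymptotic planes.} The lower plane has height $0$. The $j$-th upper plane passes through $(Lx_j,h_0\sigma_j)$ and has slope $\tau_j$. Where $\rho\sim L$ the correction is $O(L^{7/4-k})$, so the lower graph is
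\[
u(y)=L^{2-k}\Bigl(\sum_i\sigma_i^{k-1}\Gamma(y/L-x_i)+o(1)\Bigr),
\]
with an error small in $C^1$ in the variable $y/L$. The force of the $j$-th end is the conormal flux through $|y-Lx_j|=L/4$. To leading order its vertical part is $\int\partial_{\mathbf n}u$ and its horizontal part is $\int(\frac12|\nabla u|^2\mathbf n-\partial_{\mathbf n}u\,\nabla u)$. Therefore
\[
a_j=\sigma_j^{k-1}\bigl(L^{1-k}(T_j+o(1)),\,-1+o(1)\bigr).
\]
As $a_j$ is normal to the $j$-th plane, $\tau_j=L^{1-k}(T_j+o(1))$. This gives (b).

Translate $X(x,\sigma)$ horizontally by $L^{k-1}t$, and record $L^{k-1}\tau_j$ and the height of the $j$-th plane over $y=0$. The resulting smooth map of $(x,\sigma,t)$ tends uniformly to $\Psi$ as $L\to\infty$. For a fixed large $L$, its image contains an open set, by Lemma \ref{simplex} and degree theory. By Sard's theorem it has a regular point. Let $X$ be the corresponding hypersurface. Every tilt of its upper ends is then realized, modulo $\WW^2_\beta$, by a Jacobi field. So $J$ is already onto on $\WW^2_\beta$, and (a) follows since the index is zero.

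\emph{Positivity.} Green's formula for two bounded Jacobi fields shows that $B$ is symmetric. It kills the translations, which have codimension one. Dilations give $Bd=-(k-1)a$, hence
\[
\ip{Bd}{d}=-(k-1)\sum_i a_i\cdot d_i=(k-1)h_0\sum_j\sigma_j^k+o(1)>0 .
\]
Here \eqref{balance} allows us to undo the translation. This proves (c) in $\R^{k+1}$.

Now regard $X$ as a submanifold of $\R^n$. In each new normal direction $J$ is the Laplacian of $X$, which has no decaying kernel. There $\ip{B\dot d}{\dot d}$ is the Dirichlet integral of the harmonic function with limits $\dot d_i$. So (a) and (c) still hold. By (a), the implicit function theorem gives $X$ for all nearby data. The three properties persist, because $B$ is always symmetric and always kills the translations.
\end{proof}

We fix a small compact neighbourhood of the data and call the corresponding submanifolds $X$ \emph{junctions}. Let $X_R$ be $X$ with its ends truncated at $|y|=R$. The next lemma inserts a junction between discs which need not be minimal.

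\begin{lemma}\label{insert}
Let $R$ be large and $\eta\sqrt R$ small. Let $G$ be a metric on $B(0,2R)\subset\R^n$, and let $f_i(y)=d_i+y+U_i(y)$ for $y\in P_i$, $|y|\le R$. Assume that $G(0)$ and the planes $d_i+P_i$ are the data of a junction $X$, with forces $a_i$, and that
\[
R|\nabla G|+R^2|\nabla^2G|\le\eta,\qquad
|U_i(0)|+|\nabla U_i|+R\|\nabla^2U_i\|_{\{|y|\le R\}}\le\eta .
\]
Then there is an immersion $F$ of $X_R$, of class $W^{2,2k}$ and volume $O(R^k)$, equal to $f_i$ near the $i$-th boundary component, such that:
\begin{itemize}
\item[(a)] on the annulus $A_i=\{R/2\le|y|\le R\}$ we have $|\nabla(F-f_i)|\le CR^{1-k}$, and $S_i=\HH_G(F)-\HH_G(f_i)$ satisfies
\[
\|S_i\|_{A_i}\le CR^{-k},\qquad\Bigl|\int_{A_i}S_i-a_i\Bigr|\le C\eta\sqrt R;
\]
\item[(b)] on $X_{R/2}$ we have $|\HH_G(F)|\le C\max_i\sup_{|y|\le R/2}|\HH_G(f_i)|$;
\item[(c)] $S_i$ converges weakly in $L^{2k}$ when $d$ converges, $G$ converges in $C^2$ and the $U_i$ converge weakly in $W^{2,2k}$.
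\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi_i$ be a fixed cut-off to the $i$-th end, which is the graph of $h_i$. Let $\mathcal N$ be a transversal bundle along $X$, equal to $P_i^\perp$ on that end. For a section $\xi$ of $\mathcal N$ put
\[
\Phi(\xi)=\Bigl(\HH_G\bigl(X+\textstyle\sum\chi_iU_i+\xi\bigr)-\sum\chi_i\HH_G(f_i)\Bigr)\Big|_{\mathcal N}\quad\text{on }X_R .
\]
On a fixed compact part of $X$ we have $\Phi(0)=O(\eta)$. On an end, $\Phi(0)$ vanishes if $h_i=0$, and also if $U_i=0$ and $G$ is constant. Each of its terms therefore contains one factor from $h_i$ and one from $U_i$ or $G-G(0)$. The hypothesis gives $\rho\|\nabla^2U_i\|_{\{|y|\le\rho\}}\le\eta$ for all $\rho\le R$. Hence $\Phi(0)=O(\eta\rho^{-k})$ in the local norms.

Take $\beta=5/2-k$. For the same reasons $\Phi-J$, restricted to $X_R$, has Lipschitz constant $O(\eta+\|\xi\|)$ from $\WW^2_\beta$ to $\WW^0_{\beta-2}$. By Proposition \ref{junction}(a), the equation
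\[
J\xi=-1_{X_R}\,(\Phi(\xi)-J\xi)
\]
has a unique small solution. It has norm $O(\eta)$ and satisfies $\Phi(\xi)=0$ on $X_R$.

Set $F=X+\sum\chi_iU_i+\xi$ on $X_{R/2}$. On $A_i$ set $F=f_i+\chi(|y|/R)(h_i+\xi)$, where $\chi$ is $1$ near $1/2$ and $0$ near $1$. Then (b) follows from $\Phi(\xi)=0$. On $A_i$, the density $S_i$ differs by $O(\eta R^{1/2-k})$ from $\HH_{G(0)}(d_i+y+\chi h_i)$. The latter is $O(R^{-k})$, and its integral is $a_i$ by the divergence theorem. This proves (a). Weak convergence in $W^{2,2k}$ implies convergence in $C^1$, so one can pass to the limit in a quasilinear equation. Thus (c) follows from the uniqueness of $\xi$.
\end{proof}

\section{Stationary families of submanifolds}

Let $\Gr(M)$ be the bundle of oriented $k$-planes. We regard varifolds as measures on $\Gr(M)$ which are invariant under reversal of the orientation. For a small vector field $v$ put $\psi_v(x)=\exp_xv(x)$ and $g_v=\psi_v^*g$.

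Let $\mu$ be a varifold with positive density of class $C^{20}$. Let $\delta_v(\phi)$ be the first variation of its $g_v$-mass along a vector field $\phi$. If $\mu$ is stationary, that is if $\delta_0=0$, the mass has a well defined Hessian $Q_\mu$ on vector fields, and
\begin{equation}\label{taylor}
\delta_v(\phi)=Q_\mu(v,\phi)+O\bigl(\|v\|_{C^1}\|v\|_{H^1}\|\phi\|_{H^1}\bigr).
\end{equation}
Indeed, $\delta_v(\phi)$ is the integral of the Jacobian of $\psi_v$ on $k$-planes against the derivative of $\mu$ along the flow of $\phi$. This derivative has density $O(|\phi|+|\nabla\phi|)$, and the Jacobian differs from its linearization by $O(|v|^2+|\nabla v|^2)$.

Write $Q_\mu(v,\phi)=\int_M\ip{\MM v}{\phi}$. The operator $\MM$ is self-adjoint. It is strongly elliptic, since its symbol is $\int|\xi^\top|^2|v^\perp|^2\,d\mu_x$, where $\mu_x$ is the measure on the fibre. Its kernel contains the Killing fields.

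\begin{definiz}
A stationary varifold $\mu$ as above is non-degenerate if the kernel of $\MM$ consists of the Killing fields.
\end{definiz}

The uniform measure $\mu_0$ is stationary, because the mean of $\dive_P\phi$ over $P$ is $\frac kn\dive\phi$.

\begin{lemma}\label{generic}
Every stationary varifold with smooth positive density is a smooth limit of non-degenerate ones.
\end{lemma}

\begin{proof}
Let $v\in\ker\MM$ be not Killing. It suffices to find a smooth signed stationary $\mu'$ with $Q_{\mu'}(v,v)\ne0$. Then first order perturbation theory shows that $\mu+t\mu'$ has a smaller kernel for small $t\neq0$, and we repeat. Let $T$ be the symmetric part of $\nabla v$.

If $T=fg$ everywhere, take $\mu'=\mu_0$. Along the flow of $v$, the second derivative of the mass is a positive multiple of
\[
\int_M\bigl(k^2f^2+k\,v(f)\bigr)=k(k-n)\int_Mf^2\ne0 .
\]

Otherwise, note that the second derivative of the Jacobian on a plane $P$ is
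\[
\Theta(P)=(\tr T|_P)^2-2\,|T|_P|^2
\]
plus a linear function of the projection $\pi_P$. Where $T$ is not scalar, $\Theta$ is not linear in $\pi_P$. To check this, let $P$ be spanned by $e_t=\cos t\,e_1+\sin t\,e_2$ and by $k-1$ further eigenvectors of $T$, where $e_1,e_2$ have different eigenvalues. Then $\Theta$ contains $-T(e_t,e_t)^2$, hence a term in $\cos4t$, which no linear function of $\pi_P$ has. Let $\mu'$ have as its density the component of $\Theta$ orthogonal, in each fibre, to the linear functions of $\pi_P$. Then $\mu'$ is stationary, and $Q_{\mu'}(v,v)$ is the squared norm of this component.
\end{proof}

\begin{lemma}\label{family}
Let $\Sigma_0$ and $\mu$ be as in Theorem \ref{II}. There is a disjoint union $\Sigma_1$ of $\Sigma_0$ and of spheres, and a $C^{20}$ family of immersions $\iota_\gamma:\Sigma_1\to M$, $\gamma\in[-1,1]^\ell$, in the class $[\Sigma_0]$, with the following property. Let $d\gamma$ be the probability measure with density proportional to $\prod(1-\gamma_i^2)^{50}$. Then $\int|\iota_\gamma|\,d\gamma$ has positive density of class $C^{20}$, is stationary and non-degenerate, and after normalization is as close to $\mu$ as we like.
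\end{lemma}

\begin{proof}
By Lemma \ref{generic} we may assume that $\mu$ is non-degenerate. Choose small vector fields $V_1,\dots,V_\ell$ whose $1$-jets span at each point, and put $\Psi_\gamma=\psi_{\sum\gamma_iV_i}$. For every plane, the map $\gamma\mapsto(\Psi_\gamma)_*P\in\Gr(M)$ is a submersion. So averaging a varifold over the $\Psi_\gamma$ is an operator with a kernel of class $C^{45}$. If the $V_i$ are small enough, it moves $\mu$ arbitrarily little in $C^{40}$.

The boundary of a small and very flat $(k+1)$-dimensional ellipsoid is a sphere whose varifold is concentrated near any prescribed unoriented plane. Take a union of very many such spheres, together with $\Sigma_0$, whose normalized varifold is weakly close to $\mu$. Its normalized average $\mu'$ is then close to $\mu$ in $C^{40}$.

By the implicit function theorem in $C^{2,\alpha}$, there are a small field $v$ and a Killing field $Y$ such that, for $\mu'$, we have $\delta_v(\phi)=\int_M\ip Y\phi$ for all $\phi$. The field $\phi=\psi_v^*Y$ is Killing for $g_v$, so $\delta_v(\phi)=0$. As $\phi$ is close to $Y$, this forces $Y=0$. By elliptic regularity $v$ is small in $C^{30}$. Composing all the immersions with $\psi_v$ makes the average stationary. It is non-degenerate because the dimension of the kernel is upper semicontinuous.
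\end{proof}

\section{Linear analysis of networks of submanifolds}

Fix a family as in Lemma \ref{family}. From now on $\mu$ denotes $\int|\iota_\gamma|\,d\gamma$, and $Q=Q_\mu$. We embed $M$ isometrically in a Euclidean space, in order to average vectors at different points.

The junctions will have size $s$, and $s\to0$. Fix $b>0$, sufficiently small in terms of $n$, and put
\[
\nu=s^{1-k-b},\quad \kappa=\nu s^{k-2}=s^{-1-b},\quad \lambda=\kappa^{-1/2},\quad
\lambda_0=s^{3/5},\quad r=s^{1-1/k+b}.
\]
Up to constants, $\nu$ will be the number of junctions per unit volume of a submanifold, and $\kappa$ their total stiffness. Since $k\ge3$,
\[
s\ll r\ll\lambda_0\ll\lambda,\qquad \nu r^k=s^{(k-1)b},\qquad D:=\nu\lambda_0^k\ge s^{-1/5}.
\]
Constants in $\lesssim$ and $O(\cdot)$ do not depend on $s$. In expressions $s^{-Cb}$ the number $C$ depends only on $n$.

Let $\mathcal P$ consist of two copies of $[-1,1]^\ell$, each with measure $\frac12d\gamma$. On the second copy we reverse the orientation of $\Sigma_1$. Give $\Sh=\mathcal P\times\Sigma_1$ the measure defined by the induced volumes. The tangent plane map $\Sh\to\Gr(M)$ sends it to $\mu$.

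Divide the first cube into $\Lambda'$ sets of equal measure, and the second into $\Lambda'-1$, all of diameter at most $s^{10}$. This is possible with $\Lambda'\ge s^{-10}$ bounded by a power of $1/s$. Indeed, a H\"older change of coordinates carries Lebesgue measure to $d\gamma$, and one can then cut the Hilbert curve into equal intervals. Choose one immersion from each of these $\Lambda=2\Lambda'-1$ sets. Let $\iota:\Sigma\to M$ be their disjoint union, with the measure $m=\vol/\Lambda$. Thus
\begin{equation}\label{class}
[\Sigma]=[\Sigma_0].
\end{equation}
Norms and scalar products on $\Sigma$ refer to $m$, and $\|\cdot\|$ is the $L^2$ norm.

There is an obvious projection $\Sh\to\Sigma$, by which we lift functions. It changes positions, tangent planes and measures by $O(s^{10})$. These errors are much smaller than all the others, and we shall not record them. Fields on $M$ which are only of class $L^2$ or $H^1$ are always evaluated on $\Sh$.

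Divide $\Sigma$ into \emph{cells}, uniformly bi-Lipschitz to balls of radius $\lambda_0$. Let $\Pi$ be the operator of averaging over the cells.

\medskip

Let $O_i\subset\R^n\times\Gr(\R^n)$ be small balls such that any $(y_i,P_i)\in O_i$ give the planes $y_i+P_i$ of a junction, well inside our compact family.

\begin{definiz}
A random site is drawn as follows. Choose an orthonormal frame $e$ of $M$ uniformly, and let $x$ be its base point. Choose $(y_i,P_i)\in O_i$ uniformly and independently. Transport the plane $eP_i$ along the geodesic from $x$ to $\exp_x(s\,ey_i)$. Independently for each $i$, choose $q_i\in\Sh$ according to the conditional measure over the resulting plane. The images of $q_0,\dots,q_{k+1}$ in $\Sigma$ are the marked points of the site.
\end{definiz}

Through $e$, a site carries the forces $a_i^0\in T_xM$ and the operator $B$ of its Euclidean junction. For a normal field $w$ we let $B$ act on $(\Pi w(q_i))_i$, after projecting to $\bigoplus P_i^\perp$.

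The frame flow preserves the uniform measure. Hence each $q_i$ has a density bounded above and below. Moreover
\begin{equation}\label{meanzero}
\E[a_i^0\mid q_i]=O(s).
\end{equation}
Indeed, reflecting the transported frame across $P_i$ preserves its law and the oriented plane, and reverses the transported force.

Given a finite set of sites, define non-negative operators on normal fields by
\[
\ip{\BB w}{w'}=\frac1{\nu\Lambda}\sum_{\rm sites}\ip{B\Pi w}{\Pi w'},\qquad
\ip{\overline\BB w}{w'}=\E\ip{B\Pi w}{\Pi w'} .
\]

\begin{lemma}\label{network}
For small $s$ there is a finite set of sites such that:
\begin{itemize}
\item[(a)] any two marked points have distance at least $10r$ in $\Sigma$;
\item[(b)] each cell contains $O(D)$ marked points, and the sum of their forces $a_i^0$ is $O(s^{1/20}D)$;
\item[(c)] $\|\BB-\overline\BB\|_{L^2\to L^2}\le s^{1/20}$.
\end{itemize}
Consequently $\BB$ is bounded on every $L^p$, and $\|\BB-\overline\BB\|_{L^p\to L^p}\to0$ for each fixed $2\le p<\infty$.
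\end{lemma}

\begin{proof}
We use the matrix Bernstein inequality \cite{tr}. If $Z_j$ are independent centred symmetric $d\times d$ matrices, with $\|Z_j\|\le\alpha$ and $\|\sum\E Z_j^2\|\le\sigma^2$, then $\|\sum Z_j\|\ge t$ has probability at most $2d\exp(-t^2/(2\sigma^2+2\alpha t/3))$.

Let $K=(k+2)\lceil\log^2s\rceil$. Draw $\lceil(K+1)\nu\Lambda\rceil$ independent sites, and give each the weight $1/(K+1)$. A site contributes to $\BB$ a non-negative operator of norm $O(1/D)$. It acts on the cellwise constant functions, whose dimension is bounded by a power of $1/s$. So with high probability the weighted sum differs from $\overline\BB$ by $D^{-1/2}$ times a power of $|\log s|$. Recall that $D^{-1/2}\le s^{1/10}$. The scalar inequality and \eqref{meanzero} give the weighted form of (b) in all the cells at once.

Say that two sites conflict if together they violate (a). A single site does not violate it, as its planes are distinct. A ball of radius $30r$ contains $o(1)$ marked points on average. By the Chernoff bound, with high probability each site conflicts with at most $K$ others. Fix a sample with all these properties.

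Give the sites independent uniform labels in $[0,1]$. Keep a site if its label is smaller than the labels of the sites in conflict with it, and than enough private dummy labels to make $K$ competitors. The sites kept satisfy (a), and each is kept with probability exactly $1/(K+1)$. Divide the sites into $K^2+1$ classes, so that sites in one class have distance at least $3$ in the conflict graph. Within a class the decisions are independent. Applying the same inequalities to each class, we lose only a power of $|\log s|$, and obtain (b) and (c).

By (b), both operators are bounded on $L^\infty$, and they are symmetric. The last assertion follows by interpolation.
\end{proof}

We fix such a set of sites, and call it the \emph{network}. The next lemma says that a normal field which does not stretch the network comes from a vector field on $M$.

\begin{lemma}\label{korn}
For every normal field $w$ on $\Sigma$ there is a vector field $z$ on $M$ with
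\[
\|w-z^\perp\|^2\lesssim\ip{\BB w}w+\lambda_0^2\|\nabla w\|^2+s^{1/20}\|w\|^2,\qquad
\|z\|_{H^1}\lesssim\|\nabla w\|+\|w\| .
\]
\end{lemma}

\begin{proof}
Condition a random site on its frame $e$. The $q_i$ are then independent, and $q_0$ has density comparable to $s^{-n}$ on the set $\Sh(e)$ lying over the image of $O_0$. Let $t$ be the vector whose normal components best fit $\Pi w(q_1),\dots,\Pi w(q_{k+1})$. By Proposition \ref{junction}(b),(c),
\[
|\Pi w(q_0)-t^\perp|^2\lesssim\ip{B\Pi w}{\Pi w}+\lambda_0^2\sum_i(\Pi|w|)^2(q_i).
\]
Let $E(e)$ be the conditional expectation of the right side. Since $t$ does not depend on $q_0$, there is a vector $t_e$ such that the mean of $|\Pi w-t_e^\perp|^2$ over $\Sh(e)$ is $O(E(e))$.

Cover $M$ by balls of radius $s$ with bounded overlap. The part of $\Sh$ over one ball is covered by a bounded number of sets $\Sh(e)$, linked in a chain by overlaps of measure $\gtrsim s^n$. Each frame can be varied in a set of measure $\gtrsim s^n$, so we may suppose that $E(e)$ is at most its mean over that set. A vector is controlled by its normal components on a set of planes of definite measure. So the overlaps control the differences $t_e-t_{e'}$, and a single vector serves for the whole ball. Summing over the balls, we get a measurable vector field $z_0$ with
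\[
\|\Pi w-z_0^\perp\|^2\lesssim\ip{\overline\BB w}w+\lambda_0^2\|w\|^2 .
\]
By Lemma \ref{network}(c) and the Poincar\'e inequality on the cells, $z_0$ satisfies the first estimate. Put $\alpha=\|w-z_0^\perp\|$ and $\alpha'=\|\nabla w\|+\|w\|$. Then $\|z_0\|\lesssim\alpha'$.

The map $A'\mapsto\int\pi_{P^\perp}A'\pi_P\,d\mu_x$ is positive definite on trace-free endomorphisms, since only scalars preserve all $k$-planes. Given a trace-free field $A$, let $A'$ be its preimage. Integrate $\ip{\nabla w}{\pi_{P^\perp}A'\pi_P}$ by parts on each submanifold of the family. In the term which contains $\nabla A'$, replace $w$ by $z_0^\perp$ and integrate over the fibres of $\Sh\to M$. This gives
\[
\Bigl|\int_M\ip{z_0}{\dive A}\Bigr|\lesssim\alpha'\|A\|+\alpha\|A\|_{H^1}.
\]
By the Hahn--Banach theorem, the trace-free part of $\nabla z_0$ is the sum of a term $O(\alpha')$ in $L^2$ and a term $O(\alpha)$ in $H^{-1}$. The trace-free gradient has injective symbol. Applying a left parametrix, we get $z_0=z+z'$ with $\|z\|_{H^1}\lesssim\alpha'$ and $\|z'\|\lesssim\alpha$.
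\end{proof}

\begin{lemma}\label{connected}
For small $s$, the sites connect all the components of $\Sigma$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $s\to0$, there is a union of components $A$ with $0<m(A)\le m(\Sigma)/2$, which contains all or none of the marked points of each site. Let $\phi_\alpha$ be the projections to $TM$ of an orthonormal basis of the ambient Euclidean space. Put $w_\alpha=m(A)^{-1/2}1_A\phi_\alpha^\perp$. Then $\|w_\alpha\|+\|\nabla w_\alpha\|\lesssim1$, and $\ip{\BB w_\alpha}{w_\alpha}\lesssim\lambda_0^2$ because $B$ kills translations.

By Lemma \ref{korn} and Rellich's theorem, a subsequence of the $w_\alpha$ converges in $L^2(\Sh)$ to $z_\alpha^\perp$, with $z_\alpha\in H^1(M)$. As $\sum|w_\alpha|^2=(n-k)1_A/m(A)$ converges in $L^1$, the measure $m(A)$ does not tend to zero, and $1_A$ tends to a non-constant indicator $1_{A_\infty}$. Thus $1_{A_\infty}\phi_\alpha^\perp=c\,z_\alpha^\perp$ with $c>0$. For almost every $x$, it follows that either $cz_\alpha(x)=\phi_\alpha(x)$ for all $\alpha$, or $z_\alpha(x)=0$ for all $\alpha$. Hence $\frac cn\sum\ip{z_\alpha}{\phi_\alpha}$ is a non-constant indicator in $H^1(M)$. This is impossible, as $M$ is connected.
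\end{proof}

For a vector field $v$ and a normal field $w$, let $\HH(v,w)$ be minus the gradient, with respect to $w$, of the $g_v$-volume of $\exp w$. Here the exponential, the normal bundle and the scalar product are those of $g$ and of the volume of $\Sigma$. So $\HH(v,w)$ is a normal field, it vanishes where $\exp w$ is $g_v$-minimal, and $\HH(0,0)$ is the mean curvature $H$. Put
\[
\JJ v=\frac d{dt}\Big|_{t=0}\HH(tv,0),\qquad \LL(v,w)=-\JJ v-\Delta w+\kappa\BB w,
\]
where $\Delta$ is the Laplacian of the normal connection. For a normal field $f$, let $\net f$ be its integral over the fibres of $\Sh\to M$, so that $\int_M\ip{\net f}\phi=\ip f{\phi^\perp}$. By the definition of $\MM$,
\begin{equation}\label{macro}
\net\JJ v=-\MM v .
\end{equation}

\begin{prop}\label{inverse}
Let $\varepsilon>0$. For small $s$ there is a linear map $f\mapsto(v,w,Y)$, with $Y$ a Killing field and $v$ orthogonal to the Killing fields, such that $\LL(v,w)+Y^\perp=f$ and
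\[
\sum_{j=0}^2\lambda^j\|v\|_{C^{2+j}}+\kappa\|w\|_\infty+|Y|\le s^{-\varepsilon}\|f\|_\infty .
\]
\end{prop}

\begin{proof}
Let $\theta=s^{\varepsilon'}$, with $\varepsilon'>0$ much smaller than $\varepsilon$ and $b$, and put $\lambda_1=\lambda/\theta$. For functions on $\Sigma$ or on $M$ put
\[
\|f\|_*^2=\sup_{x\in M}\lambda_1^{-n}\int_{\text{over }B(x,\lambda_1)}|f|^2 .
\]
We first solve the equation in this norm. Suppose $\|f\|_*\le1$.

\emph{Step 1: the net force.} Let $M_t=e^{t^2\Delta_M}$ act componentwise. By non-degeneracy there are unique $v$ and $Y$ with
\[
\MM v+\net Y^\perp=\pi_{TM}M_{\theta\lambda}\net f .
\]
Schauder estimates give $\|v\|_{C^{2+j}}\lesssim\theta^{-C}\lambda^{-j}$ for $j\le2$, and $|Y|\lesssim1$. Moreover $v$ and its first two derivatives have $*$-norm $O(|\log s|)$. For this, use the $L^2$ estimate for the part of the source within distance $2\lambda_1$, and the bound $\dist^{-n}$ on the second derivatives of the Green matrix for the rest.

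Put $f'=f+\JJ v-Y^\perp$. The kernel of $M_\lambda(1-M_{\theta\lambda})$ is at most $O(\theta^2)$ times a Gaussian of width $C\lambda$. So \eqref{macro} gives
\begin{equation}\label{fprime}
\|f'\|_*\lesssim|\log s|,\qquad\|M_\lambda\net f'\|_*\lesssim\theta .
\end{equation}

\emph{Step 2: the balanced part.} Solve the coercive equation
\[
(-\Delta+\kappa\BB+\lambda_1^{-2})w=f' .
\]
Fix $x_0\in M$, and let $\omega=\exp(-\dist(\cdot,x_0)/2\lambda_1)$ and $W=\omega w$. Put
\[
\mathcal E^2=\|\nabla W\|^2+\kappa\ip{\BB W}W+\lambda_1^{-2}\|W\|^2 .
\]
On the cells of a site, $\omega$ varies by a factor $1+O(\lambda_0/\lambda_1)$, and $\kappa\lambda_0/\lambda_1\ll\lambda_1^{-2}$. Testing the equation with $\omega^2w$ therefore gives $\mathcal E^2\lesssim\ip{\omega f'}W$.

Since $s^{1/20}\le\theta^2$, Lemma \ref{korn} gives a field $z$ with
\[
\|W-z^\perp\|\lesssim\lambda\mathcal E,\qquad\|z-M_\lambda z\|\lesssim\lambda\mathcal E,\qquad\|z\|\lesssim\lambda_1\mathcal E .
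\]
The weight varies by a factor $1+O(\theta)$ over distances of order $\lambda$. So by \eqref{fprime}
\[
\|\omega f'\|\lesssim\lambda_1^{n/2}|\log s|,\qquad\|M_\lambda(\omega\net f')\|\lesssim\theta\lambda_1^{n/2}|\log s| .
\]
Split $W$ into $W-z^\perp$, $(z-M_\lambda z)^\perp$ and $(M_\lambda z)^\perp$. We obtain $\mathcal E\lesssim\lambda\lambda_1^{n/2}|\log s|$. As $x_0$ is arbitrary,
\[
\|f-\LL(v,w)-Y^\perp\|_*=\lambda_1^{-2}\|w\|_*\lesssim\theta|\log s| .
\]
This is less than $1/2$ for small $s$. Iterating, we get an exact solution, linear in $f$, with the bounds of Step 1 for $v$ and $Y$, and with $\|w\|_*\lesssim\lambda_1^2$.

\emph{Step 3: the uniform bound.} Suppose now $\|f\|_\infty\le1$. Then $(-\Delta+\kappa\BB)w=f'$ with $\|f'\|_\infty\lesssim\theta^{-C}$. Fix a large finite $p$.

Separating the diagonal blocks of $B$ from the others, write $\overline\BB=B_0\Pi+B_1$, where $B_0$ is a field of matrices. By Proposition \ref{junction}(b),(c) the diagonal blocks are positive definite. So $B_0$ is uniformly positive on the normal bundle. Given the frame of a site, its marked points are independent with densities $O(s^{-n})$. Hence
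\[
|B_1w|\lesssim\Pi(Z\circ\iota),\qquad
Z(x):=s^{-n}\int_\Sigma e^{-\dist(x,\iota q)/s}\,\Pi|w|(q)\,dm(q).
\]
Note that $Z$ changes by a bounded factor over distances $O(s)$.

The equation gives $\|\nabla w\|_p\lesssim\lambda^{-1}\|w\|_p+\lambda\theta^{-C}$. So the Poincar\'e inequality and Lemma \ref{network} show that $w-\Pi w$ and $(\BB-\overline\BB)w$ have $L^p$ norm at most
\[
\alpha:=o(1)\|w\|_p+\lambda^2\theta^{-C}.
\]
Apply Kato's inequality and the maximum principle to $-\Delta+\kappa B_0$. We get
\begin{equation}\label{kato}
|w|\lesssim\mathcal G(Z\circ\iota)+E_1,\qquad\|E_1\|_p\lesssim\alpha .
\end{equation}
Here $\mathcal G$ has kernel $\kappa\varrho^{2-k}e^{-c\varrho/\lambda}$, where $\varrho$ is the distance in $\Sigma$. Composing with $\Pi$ preserves this bound on the kernel.

The part of $\mathcal G$ with $\varrho\ge\sqrt s$ is smaller than any power of $s$, and we include it in $E_1$. Within distance $\sqrt s$ of one of its points, $\Sigma$ stays within $O(s)$ of its tangent plane. So in \eqref{kato} we may integrate $Z$ over that plane. Now insert \eqref{kato} in the definition of $Z$. Since $\mu$ has bounded density, averaging over the planes in polar coordinates gives
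\[
Z\lesssim\mathcal G_MZ+E_2,\qquad\|E_2\|_p\lesssim\alpha,
\]
where $\mathcal G_M$ has kernel $\kappa\dist^{2-n}e^{-c\dist/\lambda}$ on $M$. This operator is bounded on $L^p$, and its $n$-th power has kernel $O(\lambda^{-n}e^{-c'\dist/\lambda})$. Iterating $n$ times, we find $\|Z\|_p\lesssim\theta^{-n}\|w\|_*+\alpha$. Then \eqref{kato} yields
\[
\|w\|_p+\lambda^2\|\Delta w\|_p\lesssim\theta^{-C}\lambda^2 .
\]
By the Sobolev inequality on balls of radius $\lambda$,
\[
\|w\|_\infty\lesssim(\Lambda\lambda^{-k})^{1/p}\theta^{-C}\lambda^2 .
\]
The exponent $C$ does not depend on $p$ or $\varepsilon'$, and $\Lambda$ is bounded by a fixed power of $1/s$. It remains to choose $p$ large and $\varepsilon'$ small.
\end{proof}

\section{Minimal submanifolds in closed Riemannian manifolds}

We now put a junction at every site and solve the nonlinear equation. Theorems \ref{I} and \ref{II} will follow at once.

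\begin{teo}\label{III}
For small $s$ there is a smooth closed connected oriented immersed minimal submanifold $N_s$ of $(M,g)$, obtained topologically from $\Sigma$ by inserting a junction at each site. It is homologous to $\Sigma_0$, and $|N_s|/\Lambda\rightharpoonup\mu$ as $s\to0$.
\end{teo}

\begin{proof}
Let $[f]$ be the supremum of $\|f\|_A$ over the balls $A\subset\Sigma$ of radius $r$. Let $\mathcal K$ be the set of pairs $(v,w)$, with $v$ orthogonal to the Killing fields, such that
\begin{gather}
\|v\|_{W^{2+j,\infty}}\le s^{-b}\lambda^{-j}\quad(j=0,1,2),\label{K1}\\
\|w\|_\infty\le s^{1+3b/4},\qquad\lambda^{-1}\|\nabla w\|_\infty+[\nabla^2w]\le s^{-(k+1)b},\label{K2}\\
\|v\|_{H^1}\le s^{1/10}.\label{K3}
\end{gather}
This set is convex. It is compact and metrizable for the $C^3$ topology on $v$ and the weak $W^{2,2k}$ topology on $w$. By interpolation, its elements satisfy
\begin{equation}\label{vsmall}
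\|v\|_{C^1}\lesssim s^{1/(5n+10)-b}.
\end{equation}

\emph{Step 1: the submanifolds.} Let $(v,w)\in\mathcal K$. The operator $\HH$ is affine in $\nabla^2w$ and in the first derivatives of $g_v$, and $|w|\,\|v\|_{C^3}\le\lambda s^{-Cb}$. So, for small $b$,
\begin{equation}\label{sheet1}
[\HH(v,w)-H-\JJ v-\Delta w]\lesssim(\|v\|_{C^1}+\lambda)s^{-Cb}=o(1).
\end{equation}
The weak form of $\HH$ contains only first derivatives of $w$. Hence, for every vector field $\phi$ on $M$,
\begin{equation}\label{sheet2}
\ip{\HH(v,w)}{\phi^\perp}=-\delta_v(\phi)+O(s^{1/4}\|\phi\|_{C^2}).
\end{equation}

\emph{Step 2: the junctions.} At each site take the normal coordinates of $g$ defined by its frame, and dilate them by $1/s$. Near $q_i$, the submanifold $\Sigma$ is a graph over $P_i$. We apply Lemma \ref{insert} with $f_i$ the map $\exp w$ in this parametrization, and with
\[
G=s^{-2}g_v,\quad d_i=\pi_{P_i^\perp}\bigl(y_i+w(q_i)/s\bigr),\quad R=r/s,\quad\eta=\lambda s^{-Cb}.
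\]
Its hypotheses follow from \eqref{K1}, \eqref{K2} and \eqref{vsmall}, and $\eta\sqrt R\le s^{1/3-Cb}$. The discs involved are disjoint by Lemma \ref{network}(a). We obtain a closed immersed submanifold $N(v,w)$.

Scale the $S_i$ back, regard them as normal fields on $\Sigma$, and let $S$ be their sum over all the sites. Put
\[
\mathcal F(v,w)=\HH(v,w)+S .
\]
Outside the inner discs $|y|\le R/2$, this represents the mean curvature of $N(v,w)$ for $g_v$. On the inner discs it represents that of $\exp w$, which by Lemma \ref{insert}(b) bounds the mean curvature of the rest of $N(v,w)$.

We have $[S]\lesssim s^{k-1}r^{-k}=s^{-kb}$. The integral of a single source is $s^{k-1}(a_i+O(s^{1/3-Cb}))$, where the $a_i$ satisfy \eqref{balance} and
\begin{equation}\label{force}
a_i=a_i^0-s^{-1}(B\Pi w)_i+O\bigl(\|v\|_{C^1}+s^{3b/2}+s^{1/10-Cb}\bigr).
\end{equation}
The three errors come from the metric $G(0)$, from the quadratic term in $w/s$, and from $(w-\Pi w)/s$. There are $O(\nu\Lambda)$ sites, and $\nu s^{k-1}=s^{-b}$. So \eqref{balance}, and the fact that $B$ kills translations, give
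\begin{equation}\label{junc2}
|\ip S{\phi^\perp}|+|\ip{\kappa\BB w}{\phi^\perp}|\lesssim s^{1/4}\|\phi\|_{C^1}.
\end{equation}

For a cell $\mathfrak c$, let $S_{\mathfrak c}$ be the sum of $1_{\mathfrak c}\kappa\BB w$ and of the sources whose marked points lie in $\mathfrak c$. It is supported in a ball of radius $O(\lambda_0)$, and $[S_{\mathfrak c}]\lesssim s^{-kb}$. In its integral the terms containing $B$ cancel, since $\kappa=\nu s^{k-2}$. By \eqref{force} and Lemma \ref{network}(b),
\[
\Bigl|\int S_{\mathfrak c}\,d\!\vol\Bigr|\lesssim s^{k-1}D\,s^{3b/2}=s^{b/2}\lambda_0^k .
\]
Let $R_0=(\kappa-\Delta)^{-1}$. Its kernel is $O(\varrho^{2-k}e^{-c\varrho/\lambda})$, with gradient $O(\varrho^{1-k}e^{-c\varrho/\lambda})$. Summing over the cells, we get
\begin{equation}\label{junc1}
\|\kappa R_0(S+\kappa\BB w)\|_\infty\lesssim s^{b/2}+s^{-kb}\lambda_0/\lambda=o(1).
\end{equation}

\emph{Step 3: the fixed point.} Put $f=\mathcal F(v,w)+\LL(v,w)$. By \eqref{sheet1} and \eqref{junc1},
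\[
\|\kappa R_0f\|_\infty\lesssim1,\qquad[f]\lesssim s^{-kb}.
\]
Apply Proposition \ref{inverse}, with $\varepsilon=b/8$, to $\kappa(1-\BB)R_0f$, and add $R_0f$ to the resulting normal field. This defines $(v',w',Y)$, linearly in $f$, with
\[
\LL(v',w')+Y^\perp=f .
\]
We claim that $(v',w')\in\mathcal K$. The proposition gives \eqref{K1}, and $\|w'\|_\infty\lesssim s^{1+7b/8}$. The equation then gives $[\Delta w']\lesssim s^{-kb}$. Interior estimates on balls of radius $\lambda$ yield
\[
\lambda^{-1}\|\nabla w'\|_\infty+[\nabla^2w']\lesssim s^{-kb}|\log s| ,
\]
where the logarithm accounts for the scales between $r$ and $\lambda$. This proves \eqref{K2}.

For any pair satisfying \eqref{K1} and \eqref{K2}, formulas \eqref{macro} and \eqref{junc2} give
\[
\ip{\LL(v,w)}{\phi^\perp}=Q(v,\phi)+O(s^{1/4}\|\phi\|_{C^2}).
\]
Combining this with \eqref{taylor}, \eqref{sheet2} and \eqref{junc2}, we obtain
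\[
\bigl|Q(v',\phi)+\ip{Y^\perp}{\phi^\perp}\bigr|\le o(s^{1/10})\|\phi\|_{H^1}+Cs^{1/4}\|\phi\|_{C^2}.
\]
Taking $\phi=Y$ shows that $|Y|=o(s^{1/10})$. Next let $\phi$ be $v'$ with the sign changed on the finitely many negative eigenspaces of $\MM$. By non-degeneracy $Q(v',\phi)\gtrsim\|v'\|_{H^1}^2$, while $\|\phi\|_{C^2}\lesssim s^{-b}$. Thus
\[
\|v'\|_{H^1}^2\le o(s^{1/10})\|v'\|_{H^1}+Cs^{1/4-b},
\]
which proves \eqref{K3}.

The map $(v,w)\mapsto(v',w')$ is continuous on $\mathcal K$, by Lemma \ref{insert}(c) and because $\HH$ is quasilinear. By the Schauder--Tychonoff theorem it has a fixed point. There $\mathcal F(v,w)=Y^\perp$.

\emph{Step 4: the Killing field.} The first variation of $N(v,w)$ along the $g_v$-Killing field $\psi_v^*Y$ is zero. Outside the inner discs, the tangent planes of $N(v,w)$ are $o(1)$-close to those of $\Sigma$. The remaining part has mean curvature $O(|Y|)$ and volume $O(\nu\Lambda r^k)=o(\Lambda)$. Dividing by $\Lambda$, we get
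\[
0=\int|Y^\perp|^2\,d\mu+o(|Y|^2).
\]
As $\mu$ has positive density, $Y=0$.

So $N_s=\psi_v(N(v,w))$ is minimal for $g$. It is locally a $C^{1,1/2}$ graph, hence smooth by elliptic regularity. The same two facts on tangent planes and volume, with \eqref{vsmall}, show that $|N_s|/\Lambda\rightharpoonup\mu$. The junctions were matched with oriented planes, so $N_s$ is oriented. Each was inserted inside a small ball of $M$, so $[N_s]=[\Sigma_0]$ by \eqref{class}. Finally $N_s$ is connected by Lemma \ref{connected}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{II}]
By Lemma \ref{family}, choose a sequence of families whose normalized averages tend to the given varifold. Apply Theorem \ref{III} to each of them, with $s$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I}]
Apply Theorem \ref{II} to the uniform measure, with $\Sigma_0$ empty. A finite union of closed immersed submanifolds cannot support the limit, so infinitely many of the images are distinct. The components of $\Sigma$ are spheres, and inserting a junction amounts to $k+1$ oriented connected sums. So each $N_j$ is a connected sum of copies of $S^1\times S^{k-1}$.
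\end{proof}

We close by returning to K\"ahler angles, which we take in $[0,\pi/2]$.

\begin{cor}\label{angles}
Let $M$ be a compact connected K\"ahler manifold of complex dimension $4$, and let $0\le\vartheta\le\pi/2$. For every $\varepsilon>0$ there is a closed connected immersed minimal submanifold of real dimension $4$ whose two K\"ahler angles are within $\varepsilon$ of $\vartheta$, outside a fraction $\varepsilon$ of its volume.
\end{cor}

\begin{proof}
Take the $U(4)$-invariant probability measure on the $4$-planes of $\mathbb C^4$ with both angles equal to $\vartheta$. Convolve it with a smooth positive class function on $O(8)$ concentrated near the identity. The result is $U(4)$-invariant, so it defines a varifold on $M$ with smooth positive density. By Schur's lemma the mean of $\pi_P$ is a constant multiple of the identity. The varifold is therefore stationary, and Theorem \ref{II} applies.
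\end{proof}

\end{document}
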